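\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\numberwithin{equation}{subsection}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Diff}{Diff}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathbb H}
\newcommand{\OO}{\mathcal O}
\newcommand{\mm}{\mathfrak m}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\head}[1]{\medskip\textbf{\textsf{#1}}}

\title{Effective base point freeness for 3-folds in char $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Koll\'ar's effective base point free theorem for projective klt pairs of dimension $3$ in char $p>5$, with a constant independent of $p$. The divisor may have any numerical dimension. For the non-big cases we bound the genus of the base of a Fano type fibration over a curve, and the order of a numerically trivial line bundle on a $3$-fold of Fano type.
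\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The ground field $k$ is algebraically closed of char $p>5$, except in Section \ref{s-traces} where any $p>0$ is allowed. All the constants in our theorems are independent of $k$ and $p$.

\head{Base point freeness.}
Birkar and Waldron \cite[Theorem 1.2]{BW} showed that a nef divisor $D$ on a projective klt $3$-fold $(X,B)$ is semi-ample if $D-(K_X+B)$ is nef and big. Their theorem does not say which multiple of $D$ is free. In characteristic $0$, Koll\'ar \cite{K1} used vanishing theorems to show that for Cartier $D$ one multiple, depending only on the dimension, always works. Our main result is that the same is true here.

\begin{thm}\label{t-main}
There is a natural number $m$ with the following property. Let $(X,B)$ be a projective klt pair of dimension $3$ and $X\to Z$ a projective contraction. Let $D$ be a Cartier divisor which is nef$/Z$, and suppose $aD-(K_X+B)$ is nef and big$/Z$ for a natural number $a$. Then $maD$ is base point free$/Z$.
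\end{thm}

The proof is completed in Section \ref{s-main}. Most of the paper deals with divisors which are not big.

The closest earlier result is due to Bernasconi \cite{Ber}, combined with \cite{ABL}: if $D\not\equiv 0$, then $lD$ is free for all $l\gg 0$. That result has no uniform bound and leaves out the case $D\equiv 0$. For effective results on surfaces see \cite{DF}\cite{W1}.

\head{The contraction.}
When $D\not\equiv 0$ we can say more.

\begin{thm}\label{t-contraction}
There is a natural number $m_0$ with the following property. In the setting of Theorem \ref{t-main}, suppose $Z$ is a point and $D\not\equiv 0$. Let $f\colon X\to W$ be the contraction defined by $D$. Then $D\sim f^*L$ for a Cartier divisor $L$ such that $lL$ is very ample and $H^i(W,lL)=0$ for all $l\ge m_0a$ and $i>0$.
\end{thm}

The existence of $L$ comes from \cite{Ber}\cite{ABL}. For $\dim W\ge 2$ the bound is obtained in Sections \ref{s-traces} and \ref{s-bases}, by moving the boundary until suitable Frobenius traces appear on $W$.

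\head{Fibrations over curves.}
For $\dim W=1$ we need to bound the genus of $W$.

\begin{thm}\label{t-genus}
Let $(X,\Delta)$ be a projective klt pair of dimension $3$ with $\Delta$ a big $\Q$-boundary, and let $f\colon X\to W$ be a contraction onto a curve of genus $g$. If $K_X+\Delta\sim_\Q f^*M$ and $\deg M\ge 1$, then $2g-2\le 142\deg M$.
\end{thm}

In characteristic $0$ this follows from the canonical bundle formula. In char $p$ the pair induced on a general fibre need not be lc. The proof is in Sections \ref{s-adjunction} and \ref{s-curves}.

\head{Numerically trivial divisors.}
The remaining case is a question about torsion in the Picard group.

\begin{thm}\label{t-torsion}
There is a natural number $m_1$ such that $m_1N\sim 0$ for every numerically trivial Cartier divisor $N$ on a projective $3$-fold of Fano type.
\end{thm}

For $p$ above an unspecified constant, Jiang \cite{J} recently proved Kawamata--Viehweg vanishing on such $3$-folds, which gives $N\sim 0$ in that range. That paper also proves boundedness results in large characteristic, several of which it credits to J. Liu. We treat all $p>5$ and do not use these results. The main step is in Section \ref{s-trivial}.

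The number $m_0$ can be computed from the proof. The number $m_1$, and so $m$, depends on compactness arguments and is not explicit.

\section{Preliminaries}

\subsection{Conventions}
We follow the notation of \cite{BW}. In particular $a(E,X,B)$ is the log discrepancy, and $a(E,X)=a(E,X,0)$. Our statements are unaffected by extending $k$, so we assume $k$ is uncountable. A divisor and its pullbacks often get the same name.

Log resolutions of $3$-folds exist by \cite{CP}. On excellent surfaces we use the LMMP of \cite{T} and adjunction as in \cite[Chapters 3--4]{K2}. If $Y\to W$ is a morphism and $T=\Spec\OO_{W,\eta}$, then ``over $T$'' means on $Y_T=Y\times_WT$.

\subsection{The LMMP}\label{ss-lmmp}
We use the LMMP for klt $3$-folds \cite{HX}\cite{B1}\cite{BW}. For a projective lc pair $(X,B)$ of dimension $3$ we need the following \cite[1.1, 1.7, 1.8]{Wal}.
\begin{itemize}
\item Each $K_X+B$-negative extremal ray is spanned by a curve on which $K_X+B$ has degree at least $-6$.
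\item If $K_X+B$ is big over a base, some LMMP over that base ends with a log minimal model.
\item If $K_X+B$ is nef and big, it is semi-ample.
\end{itemize}

Let $X$ be a projective $\Q$-factorial $3$-fold and $\Delta\ge 0$ any $\Q$-divisor. On a log resolution take the birational transform of $\Delta$, truncated at $1$, plus the reduced exceptional divisor. A log minimal model of this pair over $X$ is a dlt pair $(Y,\Theta_Y)$ with a morphism $\pi\colon Y\to X$. The negativity lemma gives
\begin{equation}\label{e-dlt}
K_Y+\Theta_Y+\Gamma=\pi^*(K_X+\Delta),\qquad \Gamma\ge 0,
\end{equation}
and $\Gamma$ lies over the non-lc locus of $(X,\Delta)$.

\subsection{Fano type contractions}\label{ss-ft}
By a \emph{Fano type contraction} $f\colon (X,\Delta)\to W$ we mean a contraction from a projective klt $3$-fold such that $\Delta$ is a big $\Q$-boundary and $K_X+\Delta\sim_\Q f^*M$ for some $M$. Because $\Delta$ is big, its class still contains a klt boundary after we add a nef $\Q$-divisor or subtract a small multiple of one.

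If $\dim W<3$, we can change $\Delta$ in its class, pass to a terminal model, and run an LMMP$/W$ on the canonical divisor. The result is a Fano type contraction $(X',\Delta')\to W$ with the same $M$, where $X'$ is $\Q$-factorial terminal and has a $K_{X'}$-Mori fibre structure $X'\to V/W$. We call it a \emph{terminal Mori model}. The singularities of $X'$ are isolated and $V$ is $\Q$-factorial.

\begin{thm}[{\cite[Theorem 1.3 and \S4.1]{Ber}, \cite[1.1, 1.5]{ABL}}]\label{t-descent}
Let $f\colon X\to W$ be a projective contraction from a $3$-fold, with $\dim W>0$. Assume that $-(K_X+B)$ is nef and big$/W$ for some klt pair $(X,B)$, or that $f$ is birational and $W$ carries a klt pair. Then every Cartier divisor which is numerically trivial$/W$ is linearly equivalent to the pullback of a Cartier divisor.
\end{thm}

So a numerically trivial Cartier divisor can be carried through an LMMP without changing its order.

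\begin{lem}\label{l-generation}
Let $g\colon Y\to W$ be a contraction from a normal projective $3$-fold, $L$ an ample Cartier divisor on $W$, and $T=\Spec\OO_{W,\eta}$. Let $\Theta$ be a $\Q$-boundary on $Y$ such that, over $T$, the pair $(Y,\Theta)$ is lc and $K_Y+\Theta$ is ample. Then for sufficiently divisible $l$, the sheaf $g_*\OO_Y(l(K_Y+\Theta+7L))$ is generated at $\eta$ by its global sections.
\end{lem}
\begin{proof}
On a log resolution take the birational transform of $\Theta$ plus the reduced exceptional divisor, and let $(Y_1,\Theta_1)$ be a log minimal model of this pair over $W$. No negative extremal curve of $(Y_1,\Theta_1)$ is contracted over $W$, so $K_{Y_1}+\Theta_1+6L$ is nef. Thus $K_{Y_1}+\Theta_1+7L$ is nef and big, hence semi-ample, and its ample model maps to $W$.

By Serre vanishing and Castelnuovo--Mumford regularity, the direct image on $W$ of a sufficiently divisible multiple is globally generated. It is a subsheaf of the sheaf in the statement. The two agree at $\eta$ because $(Y,\Theta)$ is the lc model over $T$.
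\end{proof}

\begin{lem}\label{l-plt}
Let $(X,\Delta)$ be a projective klt $3$-fold with a $\Q$-boundary, and $h\colon X\to V$ a contraction with $K_X+\Delta\sim_\Q h^*M$. Assume either that $h$ is the identity, or that $X$ is $\Q$-factorial, $\dim V=2$ and $\Delta$ is big$/V$.

Let $C\subset V$ be a curve with generic point $\eta$, and $T=\Spec\OO_{V,\eta}$. Let $D\ge 0$ be a $\Q$-Cartier $\Q$-divisor on $V$ such that $(X,\Delta+h^*D)$ is lc but not klt over $T$, and is klt over $T\setminus\{\eta\}$. Let $H$ be an ample $\Q$-divisor on $V$. Then there is $\Delta'\ge 0$ with $K_X+\Delta'\sim_\Q h^*(M+D+H)$ such that:
\begin{enumerate}
\item over $T$, the pair $(X,\Delta')$ is lc with a unique lc place $E$, and $E$ lies over $\eta$;
\item there is a $\Q$-factorial plt surface $(Y,E+\Gamma)$, projective over $T$, which is crepant birational to $(X_T,\Delta')$ and isomorphic to it over $T\setminus\{\eta\}$; its closed fibre has support $E$, and $\Gamma\cdot E>0$;
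\item the curve $E\subset Y$ is a smooth conic over $k(C)$.
\end{enumerate}
\end{lem}
\begin{proof}
Part (1) is the usual tie breaking. Put $\Delta_0=0$ if $h$ is the identity and $\Delta_0=\Delta$ otherwise, so that $\Delta_0+rH$ is big for some $r$. Choose a resolution $\pi\colon X'\to X$ with $\pi^*(\Delta_0+rH)\sim_\Q A+G$, where $A$ is ample, $G\ge 0$, and $\pi$ is a log resolution of $\Delta$, $D$ and $G$. Write $K_{X'}+B=\pi^*(K_X+\Delta)$.

For small $\epsilon>0$ consider
$$B'=B-\epsilon\pi^*\Delta_0+\epsilon G+\lambda D,$$
with $\lambda$ maximal such that its coefficients over $T$ are at most $1$. Then $\lambda$ is close to $1$, and the components with coefficient $1$ over $T$ lie over $\eta$. After moving a little of $A$ into $G$, there is only one such component $E$. Let $A'$ be a general member of the ample class $\epsilon A+(1-\epsilon r)H+(1-\lambda)D$, and put $\Delta'=\pi_*(B'+A')$.

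On the surface $X'_T$, raise to $1$ the coefficients in $B'+A'$ of the components $E_i\neq E$ of the closed fibre. The resulting log canonical divisor is numerically $\sum a(E_i,X,\Delta')E_i$. This has positive coefficients and negative definite support, so an LMMP over $T$ contracts exactly the $E_i$. We get (2), with $\Gamma\cdot E>0$ because $A'$ meets $E$.

Now $Y$ is klt and $-E-K_Y\equiv\Gamma$ is ample. Relative Kawamata--Viehweg vanishing for surfaces \cite[Theorem 3.3]{T} gives $H^1(Y,\OO_Y(-E))=0$, so $H^0(E,\OO_E)=k(C)$. The curve $E$ is regular and $\deg K_E<0$. Hence it is a conic, and it is smooth as $p\ne 2$.
\end{proof}

\section{Frobenius traces and very ampleness}\label{s-traces}

In this section $W$ is a projective variety of dimension $n\ge 1$, not necessarily normal, and $L$ is an ample line bundle. We combine $F$-adjunction \cite{S} with the use of Seshadri constants in \cite{MS}. The idea of cutting down base loci by Frobenius methods appears in \cite{CTX}.

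\subsection{Traces}
Write $q=p^e$. A \emph{trace of level $\le a$} is an $\OO_W$-linear map
$$\phi\colon F^e_*L^{-N}\to\OO_W,\qquad e\ge 1,\quad N\le a(q-1).$$
It is \emph{compatible} with a subvariety $Z$ if it sends $F^e_*(I_ZL^{-N})$ into $I_Z$, and then it induces a trace on $Z$. Twisting and composing $\phi$ with itself gives its iterates. They have level $\le a$, and they inherit compatibility with $Z$ and surjectivity at any point.

On a normal $W$, traces correspond to sections of $(1-q)K_W+NL$. Such a trace is surjective at a point of codimension one if and only if the section vanishes there to order at most $q-1$.

Let $\fa_j\subseteq H^0(L^j)$ consist of the sections $s$ such that multiplication by $s$ kills $H^i(W,L^l)$ for all $i,l\ge 1$. These spaces form an ideal $\fa$ of the section ring. Its elements play the role of the test elements of tight closure theory.

Let $\varepsilon(L)$ be the supremum of the Seshadri constants $\varepsilon(L;x)$ over smooth points $x$. The condition $\varepsilon(L;x)>c$ is open on the smooth locus, and it implies that $L^l$ separates $\lceil cl\rceil$-jets at $x$ for $l\gg0$ \cite[\S5.1]{Laz}\cite{MS}. At a smooth point we have
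\begin{equation}\label{e-pigeon}
\mm_x^{q(r+n-1)}\subseteq(\mm_x^r)^{[q]}.
\end{equation}

\begin{lem}\label{l-lift}
Let $\phi$ be a trace of level $\le a$, where $a\ge0$. Suppose it is compatible with a subvariety $Z\subseteq W$ of dimension $d\ge1$ and surjective at the generic point of $Z$. Suppose $\varepsilon(L|_Z)>(d+1)/b$ with $b>0$. Then for every integer $m\ge a+b$ there are two sections in $\fa_m$ which lie in the image of $\phi\otimes L^m$ and are linearly independent on $Z$.
\end{lem}
\begin{proof}
Choose a smooth point $z\in Z$ where $\phi$ is surjective and $\varepsilon(L|_Z;z)>(d+1)/b$. Replace $\phi$ by a high iterate and twist it to a map $F^e_*L^{qm-N}\to L^m$.

Since $qm-N\ge qb$, the global sections of $L^{qm-N}|_Z$ surject onto $\OO_Z/\mm_z^{(d+1)q}$, and they lift to $W$ by Serre vanishing. By \eqref{e-pigeon} the sections $\phi(u)$, for $u\in H^0(W,L^{qm-N})$, surject onto $\OO_Z/\mm_z^2$.

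Multiplication by $\phi(u)$ factors as
$$L^l\to F^e_*L^{ql}\xrightarrow{\,u\,}F^e_*L^{q(l+m)-N}\to L^{l+m}.$$
As $q$ is large, $H^i(L^{ql})=0$ for all $i,l\ge1$. So $\phi(u)\in\fa_m$.
\end{proof}

\begin{lem}\label{l-centre}
Let $U\subseteq H^0(L^j)$ be a nonzero subspace and $Z$ a component of its base locus, with generic point $\eta$. Suppose some trace of level $\le a$ is surjective at $\eta$. Then there are $\lambda\in[0,(n+1)j]$ and a trace $\psi$ of level $\le a+\lambda+1$ which is compatible with $Z$ and surjective at $\eta$.

If moreover all members of $U$ have multiplicity at least $tj$ at a smooth point $x$, then everything in the image of $\psi$ has multiplicity at least $\lambda t-n$ at $x$.
\end{lem}
\begin{proof}
Let $\fb$ be the base ideal of $U$ and $I=I_Z$. Fix $i_0$ with $I^{i_0}\subseteq\fb$ at $\eta$, and $r$ such that $I^iL^r$ is globally generated for all $i<i_0$. Let $\phi$ be a high iterate of the given trace.

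Let $\nu$ be maximal such that $\phi(u\,\cdot)$ is surjective at $\eta$ for some product $u$ of $\nu$ members of $U$. At $\eta$ the ideal $\fb$ has a reduction with at most $n$ generators, so $\fb^{(n+1)q}\subseteq\fb^{[q]}$ for large $q$. Hence $\lambda:=j\nu/q\le(n+1)j$.

By maximality, $\phi(u\,\cdot)$ sends $\fb$, and hence $I^{i_0}$, into $I$ at $\eta$. Let $i<i_0$ be maximal such that it does not send $I^i$ into $I$ at $\eta$. Choose $v\in H^0(I^iL^r)$ such that $\psi=\phi(uv\,\cdot)$ is surjective at $\eta$. Then $\psi$ sends $I$ into $I$ at $\eta$, and so everywhere since $I$ is prime. For large $q$ its level is at most
$$\frac{N+j\nu+r}{q-1}\le a+\lambda+1.$$
The last claim follows from $\mult_xu\ge\lambda tq$ and \eqref{e-pigeon}.
\end{proof}

\begin{prop}\label{p-seshadri}
There is $C_n$, depending only on $n$, such that if $W$ has a nonzero trace of level $\le a$ with $a\ge1$, then $\varepsilon(L)\ge 1/(C_na)$.
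\end{prop}
\begin{proof}
We use induction on $n$, with $C_1=1$. By induction and Lemma \ref{l-lift}, there is $c=c(n)\ge1$ such that the following holds.

\smallskip
$(*)$ \emph{In Lemma \ref{l-centre} assume $a\ge 1$ and $\dim Z\ge1$. Then for every integer $m\ge c(a+\lambda)$ there are two sections in $\fa_m$ which lie in the image of $\psi\otimes L^m$ and are linearly independent on $Z$.}
\smallskip

Take a high iterate of the given trace and multiply by a section of bounded degree, so that $N$ becomes divisible by $\lceil a\rceil$. Replacing $L$ with $L^{\lceil a\rceil}$, we may then assume $a=2$. Let $W^\circ$ be the open set where $W$ is smooth and the trace is surjective. Put $t_i=\frac12(6c)^{-i}$ and $J=c(2+2n/t_n)+1$.

Suppose first that $h^0(L^j)\ge2$ for some $j\le J$. Then some divisor in $|L^j|$ has a component $Z$ meeting $W^\circ$. By Lemma \ref{l-centre} and induction, $\varepsilon(L|_Z;z)$ is bounded below in terms of $n$ at a general $z\in Z$. A curve $\Gamma\not\subseteq Z$ through $z$ satisfies $jL\cdot\Gamma\ge\mult_z\Gamma$. So $\varepsilon(L;z)$ is bounded below.

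Now suppose $h^0(L^j)\le1$ for all $j\le J$, and fix $x\in W^\circ$. For $0\le i<n$ we construct a subspace $U_i\subseteq H^0(L^{j_i})$ whose members have multiplicity at least $t_ij_i$ at $x$, and whose base locus has dimension at most $n-1-i$ at $x$. A dimension count gives $U_0$.

Given $U_i$, apply $(*)$ with $m=\lceil c(2+\lambda)\rceil$ to each positive-dimensional component $Z\ni x$ of its base locus. We get $m>J$, hence $\lambda>2n/t_i$ and $m\le3c\lambda$. So there is a section of $L^m$, nonzero on $Z$, whose multiplicity at $x$ is at least
$$\lambda t_i-n\ge\lambda t_i/2\ge t_{i+1}m.$$
Suitable powers of these sections and of the members of $U_i$ span $U_{i+1}$. Finally $x$ is an isolated base point of $U_{n-1}$, so $\varepsilon(L;x)\ge t_{n-1}$.
\end{proof}

The next criterion asks for nothing at closed points. This matters because klt $3$-fold singularities need not be $F$-pure.

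\begin{prop}\label{p-criterion}
Let $a,b$ be natural numbers. Assume that:
\begin{enumerate}
\item $W$ has a nonzero trace of level $\le ba$;
\item for every $j\ge 1$ and every positive-dimensional component $Z$ of the base locus of a nonzero subspace of $H^0(L^j)$, some trace of level $\le b(a+j)$ is surjective at the generic point of $Z$.
\end{enumerate}
Then $L^l$ is very ample and has no higher cohomology for all $l\ge Ca$, where $C$ depends only on $n$ and $b$.
\end{prop}
\begin{proof}
By Proposition \ref{p-seshadri} and Lemma \ref{l-lift}, $\fa_j\neq0$ for some $j$ with $j/a$ bounded. If the base locus of $\fa_j$ has positive dimension, then by $(*)$ this dimension drops when $j$ is replaced by a bounded multiple. So we may assume that the base locus is finite. Choose $s_1,\dots,s_n\in\fa_j$ with finitely many common zeros.

Put $u_r=s_r^{2^{r-1}}$, $d_r=2^{r-1}j$ and $D_r=d_1+\dots+d_r$. Let $\mathcal K_r$ be the Koszul complex of $u_1,\dots,u_r$, placed in degrees $\le0$. Writing $(l)$ for the twist by $L^l$, we have exact sequences
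$$\HH^i(\mathcal K_{r-1}(l-d_r))\xrightarrow{u_r}\HH^i(\mathcal K_{r-1}(l))\to\HH^i(\mathcal K_r(l))\to\HH^{i+1}(\mathcal K_{r-1}(l-d_r)).$$
By induction on $r$, the ideal $\fa^{2^r}$ kills $\HH^i(\mathcal K_r(l))$ for $i\ge1$ and $l>D_r$. In this range the first map is therefore zero, and the second is injective.

The cohomology sheaves of $\mathcal K_n$ have finite support, so $\HH^i(\mathcal K_n(l))=0$ for $i\ge1$. It follows that $\HH^i(\mathcal K_r(l))=0$ for all $r$, all $i\ge1$ and all $l>D_n$. The case $r=0$ is the required vanishing.

For $l>2D_n$ the same sequences show that $H^0(L^l)$ surjects onto $\HH^0(\mathcal K_n(l))$, which is the space of sections of $L^l$ on the finite scheme $u_1=\dots=u_n=0$. So $A=L^{2^{n+1}j}$ is generated on that scheme, and it is generated elsewhere by powers of the $s_r$. For $l>2^{n+1}nj+D_n$ the bundle $L^l$ is $0$-regular with respect to $A$. Hence $L^l\otimes A$ is very ample \cite[Example 1.8.22]{Laz}.
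\end{proof}

\section{Bases of dimension two and three}\label{s-bases}

A klt pair with arbitrary coefficients may fail to be $F$-pure even in codimension two. We use Lemma \ref{l-generation} to make most of the boundary move, at the cost of a bounded multiple of $L$. What is left is controlled by standard coefficients, as in \cite{HX}.

\begin{prop}\label{p-bases}
Let $f\colon(X,\Delta)\to W$ be a Fano type contraction with $\dim W\ge2$. Suppose $K_X+\Delta\sim_\Q af^*L$, where $L$ is ample and Cartier and $a$ is a natural number. Then the assumptions of Proposition \ref{p-criterion} hold with $b=48$.
\end{prop}
\begin{proof}
\emph{Step 1.} If $\dim W=2$ we may assume $X$ is $\Q$-factorial. If $\dim W=3$ we replace $(X,\Delta)$ by $(W,f_*\Delta)$.

In the latter case points of codimension at most one are easy. Choose $r$ such that $r\Delta\sim r(aL-K_W)$ is integral, and effective divisors $D_v\sim-vK_W+N_0L$ for $0\le v<r$. Write $q-1=ur+v$. For large $q$ the divisor $ur\Delta+D_v$ has coefficients at most $q-1$. So it defines a trace of level $\le a+1$ which is surjective in codimension one.

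Now let $C$ be a curve which is a component of the base locus of $U\subseteq H^0(L^j)$. Let $\eta$ be its generic point, $T=\Spec\OO_{W,\eta}$ and $\kappa=k(C)$. Let $D$ be the average of the divisors of sufficiently many general members of $U$, and let $\lambda$ be its lc threshold over $T$ with respect to $(X,\Delta)$.

Some divisor over $\eta$ has log discrepancy at most $2$, so $\lambda\le2$. Also $(X,\Delta+\lambda D)$ is klt over $T\setminus\{\eta\}$. Put $c=a+2j+1$. Lemma \ref{l-plt} gives $\Delta'$ with $K_X+\Delta'\sim_\Q cL$, and a surface $(Y,E+\Gamma)$ over $T$. We will construct a trace of level $\le6c+36$ which is surjective at $\eta$.

\medskip
\emph{Step 2.} Write $\Gamma|_E=\sum\gamma_PP$. By plt adjunction,
$$\Diff_E(\Gamma)=\sum d_PP,\qquad d_P=1-\frac1{r_P}+\gamma_P<1,\qquad\sum d_P\deg P=2,$$
where the $r_P$ are natural numbers.

Let $\Theta_0$ be $E+\frac65\Gamma$ with its coefficients truncated at $1$. Let $\pi\colon(Y',\Theta)\to(Y,\Theta_0)$ be the lc modification. Thus $\Theta$ is the birational transform of $\Theta_0$ plus the reduced exceptional divisor, $(Y',\Theta)$ is lc, and $K_{Y'}+\Theta$ is $\pi$-ample. It is obtained by running an LMMP on a log resolution and then contracting the curves of degree zero, which is possible as $Y$ has rational singularities. Identify $E$ with its birational transform, and put
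$$G=K_{Y'}+\Theta-\pi^*(K_Y+E+\Gamma),\qquad G|_E=\sum g_PP.$$

We claim that
$$g_P=\min\{\gamma_P/5,\ 1-d_P\}.$$
The negativity lemma gives $G\le\frac15\pi^*\Gamma$, so $g_P\le\gamma_P/5$. The number $d_P+g_P$ is a coefficient of the different of an lc pair, so $g_P\le1-d_P$. If there is neither truncation nor modification near $P$, the first inequality is an equality. Otherwise a second component of $\lfloor\Theta\rfloor$ passes through $P$, and the second inequality is an equality.

In particular $G\cdot E>0$. So $K_{Y'}+\Theta$ is ample over $T$.

\medskip
\emph{Step 3.} Define $B_E=\sum b_PP$ by
$$b_P=d_P-5g_P=\max\{1-1/r_P,\ 6d_P-5\}.$$
We show that $(E,B_E)$ is globally $F$-regular. This means that for every effective divisor $Q$ and suitable arbitrarily large $q$, some section of $(1-q)K_E$ with divisor $\ge\lceil(q-1)B_E\rceil+Q$ defines a splitting of Frobenius. By duality this is the nonvanishing of the Frobenius map
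$$H^1(E,K_E)\to H^1(E,qK_E+\lceil(q-1)B_E\rceil+Q),$$
so it can be checked over $\overline\kappa$.

Each point of $\Supp B_E$ has $d_P\ge\frac12$. So it has degree at most $4$ and is separable over $\kappa$. Thus the coefficients do not change over $\overline\kappa$, where $E$ becomes $\PP^1$.

If all $d_P\le\frac56$, then $B_E$ has standard coefficients and degree less than $2$. Otherwise fix a point with $d_P>\frac56$. The numbers $d_P$ at the other points of $\Supp B_E$ add up to less than $\frac76$. So either there is at most one other point, or there are two and both have $b_P=\frac12$.

In every case $B_E$ is bounded above by a klt boundary with standard coefficients and degree less than $2$. Such a pair on $\PP^1$ is globally $F$-regular for $p>5$ \cite[Theorem 4.2]{Wat}.

\medskip
\emph{Step 4.} Extend $Y'$ to a normal projective $3$-fold $\overline Y$ over $W$, on which every prime divisor of $X$ not mapping into $C$ appears. Write $K$ for its canonical divisor, and keep the names $E$ and $\Theta$ for the closures. Let $\overline\Delta$ be the crepant transform of $\Delta'$, so that $K+\overline\Delta\sim_\Q cL$. Extend $G$ as $\Theta-\overline\Delta$, and put $\Xi=\overline\Delta-E-5G$. Then
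$$-(K+E)+(6c+35)L\sim_\Q\Xi+5(K+\Theta+7L),$$
and over $T$ we have $\Diff_E(\Xi)=B_E$.

Call a rational section \emph{admissible} if it has no pole along the prime divisors of $Y$, nor along the prime divisors of $X$ not mapping into $C$. Along all these divisors $\Xi$ has nonnegative coefficients.

By Lemma \ref{l-generation} and Serre vanishing over $T$, there is $l_0$ with the following property. For every multiple $l$ of $l_0$, there are admissible sections of $-l(K+E)+l(6c+35)L$ whose residues on the conic span the $\kappa$-vector space
$$H^0(E,-l(K_E+B_E))\subseteq H^0(E,-lK_E).$$

Since $-(K_Y+E)$ is ample over $T$, we can choose finitely many natural numbers $v$, representing all classes modulo $l_0$, and admissible sections $\sigma_v$ of $-v(K+E)+N_0L$ which do not vanish along $E$. Let $Q$ be the sum of the divisors of their residues.

For large $q$ write $q-1=l+v$ and multiply the sections above by $\sigma_v$. We get admissible sections of $(1-q)(K+E)+NL$ with $N\le(6c+36)(q-1)$. By Step 3, for suitable $q$ the $\kappa$-span of their residues contains a splitting. The maps $F^e_*\OO_E\to\OO_E$ which kill $\kappa$ form a $\kappa$-subspace. So one of our sections has a residue which does not kill $\kappa$.

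This section defines a map $F^e_*L^{-N}\to\OO$ on $X\setminus f^{-1}C$ and on $Y$, compatible with $E$. Its direct image is defined on $W\setminus C$ and at $\eta$, hence on all of $W$ by normality. The resulting trace induces a nonzero map on the residue field $\kappa$. So it is surjective at $\eta$.

\medskip
\emph{Step 5.} It remains to find a nonzero trace when $\dim W=2$. Let $\eta$ be the generic point of $W$. The generic fibre is a smooth conic. Repeat Steps 2--4 with this conic in the role of $Y$, $Y'$ and the curve $E$, and with the divisor $E$ omitted from all formulas. Here $\overline Y=X$, $\Gamma=\Delta$, $r_P=1$ and $c=a$, and admissible means regular on $X$. We get a nonzero trace of level $\le6a+36$.
\end{proof}

\section{Adjunction to curves}\label{s-adjunction}

The first lemma is a numerical form of Witaszek's canonical bundle formula \cite{W2}, with an explicit bound on the inseparable term. Intersection with $\gamma$ always means intersection with its pullback.

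\begin{lem}\label{l-conic}
Let $h\colon X\to V$ be either a $\PP^1$-bundle over a smooth projective curve, or a $K_X$-Mori fibre space from a projective $\Q$-factorial terminal $3$-fold onto a surface. Let $\gamma$ be the fundamental class of $V$ in the first case, and a nef divisor on $V$ in the second. Let $\Delta\ge0$ have horizontal coefficients at most $1$, and suppose $K_X+\Delta\equiv h^*M$.

Then either $M\cdot\gamma\ge K_V\cdot\gamma$, or there is a normal projective variety $S$, generically finite of some degree $n$ over $V$, such that
$$M\cdot\gamma\ge\frac56K_V\cdot\gamma+\frac1{6n}K_S\cdot\gamma.$$
\end{lem}
\begin{proof}
Put $\zeta=h^*K_V-K_X$ and $e=-\zeta^2\cdot\gamma$. In the first case $e=0$. In the second, $h$ is a generically smooth conic bundle outside finitely many points of $V$, and $-h_*(\zeta^2)$ is the class of its discriminant. So $e\ge0$.

Let $\sum b_iS_i$ be the horizontal part of $\Delta$. Write $S_i\equiv\frac{n_i}2(\zeta-h^*M_i)$, where $n_i$ is the degree of $S_i$ over $V$. Put $x_i=M_i\cdot\gamma$ and $\theta_i=b_in_i/2$, so that $\sum\theta_i=1$. The vertical part of $\Delta$ is the pullback of an effective divisor, hence
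$$M\cdot\gamma\ge K_V\cdot\gamma-\sum\theta_ix_i.$$
For $i\ne j$ we have $0\le S_i\cdot S_j\cdot\gamma=-\frac{n_in_j}4(e+2x_i+2x_j)$, so $x_i+x_j\le0$.

We may assume $\sum\theta_ix_i>0$, and say $x:=x_1>0$. Then $x_i\le-x$ for $i\neq1$. So $\theta_1>\frac12$ and $n:=n_1\ge2$. Adjunction to the normalization $S$ of $S_1$ gives
$$K_S\cdot\gamma\le(K_X+S_1)\cdot S_1\cdot\gamma=nK_V\cdot\gamma-(n^2-n)x-\frac{n^2-2n}4e.$$
Thus $K_S\cdot\gamma<nK_V\cdot\gamma$, so $S\to V$ is inseparable and $n\ge7$. Therefore
$$\sum\theta_ix_i\le x\le\frac16\Big(K_V\cdot\gamma-\frac1nK_S\cdot\gamma\Big).\qedhere$$
\end{proof}

\begin{lem}\label{l-surface}
Let $h\colon S\to C$ be a contraction from a normal projective surface onto a curve of genus $g\ge1$. Let $B\ge0$ have horizontal coefficients at most $1$, and suppose $K_S+B\equiv h^*M$. Then $\deg M\ge\frac56(2g-2)$.
\end{lem}
\begin{proof}
The assumptions are preserved when we pass to the minimal resolution and then to a relatively minimal model. If $B$ has a horizontal component, $h$ is now a $\PP^1$-bundle. Lemma \ref{l-conic} applies, and any curve covering $C$ has positive genus. Otherwise $h$ is an elliptic fibration, since $p>3$, and the canonical bundle formula gives $\deg M\ge2g-2$.
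\end{proof}

\begin{lem}\label{l-adjunction}
In Lemma \ref{l-plt}, assume that $X$ is $\Q$-factorial and that the normalization $C^\nu$ has genus $g\ge1$. Then $(M+D)\cdot C\ge\frac56(2g-2)$.
\end{lem}
\begin{proof}
Apply \eqref{e-dlt} to $(X,\Delta')$. Over $T$ the resulting dlt pair is crepant and not klt, so $E$ appears on it as a divisor. Adjunction gives $B\ge0$ on the projective surface $E^\nu$, with horizontal coefficients at most $1$, such that $K_{E^\nu}+B$ is numerically the pullback of $M+D+H$. By Lemma \ref{l-plt}(3), $E^\nu\to C^\nu$ is a contraction. Apply Lemma \ref{l-surface} and let $H$ tend to zero.
\end{proof}

\section{Fibrations over curves}\label{s-curves}

In this section we prove Theorem \ref{t-genus}.

\begin{lem}\label{l-ruled}
Let $S\to C$ be a contraction from a normal projective surface onto a curve of genus $g\ge1$. Let $N$ be a nef $\Q$-divisor of degree $r>0$ on a fibre. Then $K_S\cdot N+N^2/r\ge0$. If the general fibre is $\PP^1$, then $K_S\cdot N+N^2/r\ge r(2g-2)$.
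\end{lem}
\begin{proof}
We may assume $S$ is smooth. If the general fibre is not $\PP^1$, then $K_S$ is pseudo-effective and there is nothing to prove. On a $\PP^1$-bundle the second inequality is an equality. Contracting a vertical $(-1)$-curve of $N$-degree $\mu$ lowers the left side by $\mu-\mu^2/r$, which is nonnegative as $0\le\mu\le r$.
\end{proof}

\begin{lem}\label{l-degree}
Let $S$ be a regular del Pezzo surface over a field, with $\rho(S)=1$ and $K_S^2\le9$. Let $\Xi\equiv-uK_S$ be effective, with $u\le\frac{21}{20}$ and coefficients less than $1$. Then every non-klt point $y$ of $(S,\Xi)$ has degree $r<30$.
\end{lem}
\begin{proof}
Put $A=-K_S$. Discard the components of $\Xi$ which miss $y$, and write $\Xi=\sum b_iC_i$ and $\mu_i=\mult_yC_i$. The birational transform of $C_i$ on the blowup of $y$ has $\chi(\OO)\le h^0(\OO)\le A\cdot C_i$. So the genus formula gives
$$\mu_i(\mu_i-1)r\le C_i^2+A\cdot C_i.$$

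Suppose some $b_i\ge\frac12$. Then $C_i\equiv\lambda A$ with $\lambda\le2.1$. If $\mu_i\ge2$, then $2r\le9(\lambda^2+\lambda)<60$. If $\mu_i=1$, inversion of adjunction gives $r\le(\Xi-b_iC_i)\cdot C_i\le9u\lambda<30$.

Suppose all $b_i<\frac12$. Since $\mu:=\sum b_i\mu_i\ge1$, we get
$$9u^2\ge\Xi^2\ge\mu^2r-\sum b_i^2(\mu_ir+A\cdot C_i)\ge\frac r2-\frac{9u}2.$$
So again $r<30$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-genus}]
Put $d=\deg M$ and $w=2g-2$. We may assume $w>0$. Let $P$ be a point of $W$, as well as its pullback to any variety over $W$, and put $\kappa=k(W)$. By \ref{ss-ft} we may assume $X$ is a terminal Mori model, with Mori fibre structure $h\colon X\to V/W$.

\medskip
\emph{Step 1.} Suppose $\dim V=2$. The generic fibre $X_\kappa$ is of del Pezzo type, so $H^1(\OO_{X_\kappa})=0$ by \cite[Theorem 5.7]{BT}. Hence $V_\kappa$ is a conic, and $V$ is birationally ruled over $W$ with rational singularities. Contract all but one component of each fibre to get a projective $\Q$-factorial surface $V_1$ with $\rho(V_1)=2$.

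Let $\xi$ be the class on $V_1$ with $\xi^2=0$ and $\xi\cdot P=2$. Write $K_{V_1}\equiv-\xi+w'P$. If $V_1$ has a curve $C_1$ with $C_1^2<0$, write $C_1\equiv\frac r2(\xi-xP)$, where $r=C_1\cdot P$ and $x>0$. Otherwise put $x=0$. In both cases $N=\xi+xP$ is nef, and
$$N^2=4x,\qquad K_V\cdot N=2w'-2x.$$

Lemma \ref{l-ruled} gives $w'\ge w$. It also gives $K_S\cdot N\ge-2nx$ for every normal surface $S$ of degree $n$ over $V$, because $N$ has degree at least $2$ on the fibres of the Stein factorization of $S\to W$. So by Lemma \ref{l-conic},
$$2d\ge\tfrac53w'-2x.$$

If $C_1$ exists and $r\ge7$, then
$$0\le(K_{V_1}+C_1)\cdot C_1=rw'-(r^2-r)x,$$
so $x\le w'/6$. In this case, and when $x=0$, we get $d\ge\frac23w$.

If $r\le6$, let $C\subset V$ be the birational transform of $C_1$, so that $C^2<0$. Let $\lambda$ be the lc threshold of $h^*C$ over the generic point of $C$. Lemma \ref{l-adjunction} gives $6d\ge(dP+\lambda C)\cdot C\ge\frac56w$.

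\medskip
\emph{Step 2.} From now on $V=W$, so $\rho(X)=2$. Put $A=-K_X$. The surface $X_\kappa$ is a regular del Pezzo surface of Picard number one. Since $p>5$, it is geometrically canonical \cite[Theorem 3.7]{BT}, so it has degree at most $9$, and it is geometrically $F$-split \cite{KT}. By duality $X_\kappa$ itself is $F$-split.

Suppose $A+(21d+120)P$ is nef. Then $A+sP$ is ample for some integer $s\le21d+121$. For large $q$, the sections of $(q-1)(A+sP)$ span $H^0(X_\kappa,(q-1)A)$ over $\kappa$. This space contains a splitting, so one of these sections does not kill $\kappa$. Its direct image is a nonzero map $F^e_*\OO_W((1-q)sP)\to\OO_W$. Therefore $w\le s\le142d$.

\medskip
\emph{Step 3.} Now assume $A+(21d+120)P$ is not nef. It is enough to find a horizontal curve $C$ and a $\Q$-divisor $\Xi\ge0$ such that:
\begin{itemize}
\item on $X_\kappa$, the coefficients of $\Xi$ are less than $1$ and $\Xi\equiv uA$ with $u\le\frac{21}{20}$;
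\item $(X,\Xi)$ is lc but not klt at the generic point of $C$;
\item $(K_X+\Xi)\cdot C\le dP\cdot C$.
\end{itemize}
Indeed, $P\cdot C<30$ by Lemma \ref{l-degree}. Then Lemma \ref{l-adjunction}, applied to the identity of $(X,0)$ and the divisor $\Xi$, gives $30d\ge\frac56w$.

Since $\Delta\equiv A+dP$, some horizontal component $G$ of $\Delta$ satisfies $G\equiv\lambda(A+d'P)$ with $\lambda>0$ and $d'\le d$. Put $D=G/\lambda$.

Suppose $(X_\kappa,D)$ is not klt. Then some convex combination $\Xi$ of $\Delta$ and $D$ is lc but not klt on $X_\kappa$, and $K_X+\Xi\equiv d''P$ with $d''\le d$. If the horizontal coefficients of $\Xi$ are less than $1$, we take for $C$ the closure of a non-klt point.

Otherwise let $S$ be a horizontal component with coefficient $1$, and let $S^\nu\to W'\to W$ be the Stein factorization. Then $\deg(W'/W)\le A\cdot S_\kappa\le9$. Adjunction and Lemma \ref{l-surface} give $9d\ge\frac56w$.

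\medskip
\emph{Step 4.} Finally suppose $(X_\kappa,D)$ is klt, so that $\lambda>1$. The denominator of $\lambda$ is at most $9$, so $\lambda\ge\frac{10}9$. Hence $\Theta=\frac{21}{20}D$ has coefficient less than $1$. The divisor
$$N=K_X+\Theta+6P\equiv\tfrac1{20}\big(A+(21d'+120)P\big)$$
is ample over $W$ but is not nef.

Apply \eqref{e-dlt} to $(X,\Theta)$. Here $\Gamma$ is exceptional. Take an extremal ray $R$ on $Y$ with $N\cdot R<0$. Then $P\cdot R>0$, so $(K_Y+\Theta_Y+6P)\cdot R\ge0$ by the cone theorem. Thus $\Gamma\cdot R<0$, and $R$ comes from the cone of curves of a component of $\Gamma$.

The image of this component in $X$ is a curve $C$ with $N\cdot C<0$. So $C$ is horizontal, and it lies in the non-lc locus of $(X,\Theta)$. The lc threshold $u$ of $D$ at its generic point lies between $1$ and $\frac{21}{20}$. Both $(K_X+D)\cdot C$ and $(K_X+\Theta)\cdot C$ are at most $dP\cdot C$. So $\Xi=uD$ is as required in Step 3.
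\end{proof}

\section{Numerically trivial divisors}\label{s-trivial}

Let $X$ be a projective $3$-fold of Fano type. On a resolution of $X$, every numerically trivial line bundle descends to $X$ by Theorem \ref{t-descent}, so it is torsion by \cite[Theorem 1.2]{BW}. As $k$ is uncountable, the Picard and Albanese varieties of the resolution are trivial. In particular the class group of $X$ is countable.

\begin{lem}\label{l-fibred}
If $X$ has a contraction onto a curve or a surface, then $2N\sim0$ for every numerically trivial Cartier divisor $N$.
\end{lem}
\begin{proof}
We may assume $X$ is a terminal Mori model $h\colon X\to V$ with $\dim V>0$. By Theorem \ref{t-descent}, $N$ descends to $V$. If $V$ is a curve then $V=\PP^1$.

Otherwise let $V'$ be a resolution of $V$. If it has Kodaira dimension at most $0$, then it is rational or birational to a K3 or Enriques surface, as its Albanese variety is trivial. In these cases $2N\sim0$.

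Suppose $V'$ has positive Kodaira dimension. Let $H$ be the pullback to $V'$ of the canonical divisor of its minimal model. Since $p>3$, rational curves of $H$-degree zero do not cover $V'$. By the surface LMMP, $K_{S'}+3H$ is therefore pseudo-effective for every smooth projective surface $S'$ generically finite over $V'$.

Let $\gamma$ be ample on $V$. Then $K_V\cdot\gamma\ge H\cdot\gamma>0$, so $K_S\cdot\gamma\ge-3nK_V\cdot\gamma$ for every normal $S$ of degree $n$ over $V$. Choose a klt boundary $\Delta$ with $K_X+\Delta\equiv-\epsilon h^*\gamma$ and $\epsilon>0$. Lemma \ref{l-conic} gives $-\epsilon\gamma^2\ge\frac13K_V\cdot\gamma>0$, a contradiction.
\end{proof}

The vanishing in the next proof also appears in \cite{J}.

\begin{lem}\label{l-large}
If $X$ is a $\Q$-factorial klt Fano $3$-fold with $(-K_X)^3>27$, then $2N\sim0$ for every numerically trivial Cartier divisor $N$.
\end{lem}
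\begin{proof}
For some $u<1$ there is an effective divisor in the class $-uK_X$ with multiplicity at least $3$ at a smooth point. Break ties as in Lemma \ref{l-plt} and take a dlt model. We get a $\Q$-factorial plt pair $(Y,S+\Delta)$ with $S$ prime, $\Delta$ big, and $K_Y+S+\Delta\sim_\Q0$.

Run an LMMP on $K_Y+\Delta\equiv-S$. It preserves these properties and ends with a Mori fibre space. By Lemma \ref{l-fibred} we may assume $\rho(Y)=1$. Then $S$ is ample, and $(S,\Diff_S(0))$ is a klt log del Pezzo surface. In particular $N|_S\sim0$.

By \cite[Corollary 3.7]{HW} there are exact sequences
$$0\to\OO_Y(N-(j+1)S)\to\OO_Y(N-jS)\to\OO_S(G_j)\to0,$$
where $G_j\equiv-jS|_S-B_j$ and $0\le B_j\le\Diff_S(0)$. Kawamata--Viehweg vanishing holds on $S$ \cite[Theorem 1.1]{ABL}. So by duality $H^1(S,G_j)=0$ for $j\ge1$.

For large divisible $j$ we have $H^1(Y,N-jS)=0$ because $Y$ is normal. Descending induction gives $H^1(Y,N-S)=0$. Hence $N$ has a nonzero section, and $N\sim0$.
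\end{proof}

The general fibre of a pencil on a smooth $3$-fold may be singular, so we will work with the generic fibre. For this we need a uniform form of resolution.

\begin{lem}\label{l-uniform}
For every $d$ there is a natural number $c$, independent of $k$, with the following property. Let $\Sigma_0$ be a geometrically integral surface of degree at most $d$ in a projective space over $k(t)$, with hyperplane class $H$. Then there are a birational morphism $\Sigma\to\Sigma_0$ from a regular projective surface, and a very ample divisor $P$ on $\Sigma$, such that $|cH-P|\neq\emptyset$.
\end{lem}
\begin{proof}
Otherwise take, for each $i$, a surface over a field $\kappa_i=k_i(t)$ for which $c=i$ fails. These surfaces belong to one family of finite type over $\Z$. So they define a geometrically integral surface over a nonprincipal ultraproduct $\kappa^*$ of the $\kappa_i$. By Lipman's resolution theorem, this surface admits $\Sigma$, $P$ and $c$ as in the statement.

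These data are defined over a finitely generated ring, so they specialize to $\kappa_i$ for almost all $i$. Every requirement except regularity is constructible, and hence is preserved.

If $\kappa^*$ has characteristic $0$, then $\Sigma$ is smooth, and smoothness is preserved too. Otherwise $t$ is a $p$-basis of $\kappa^*$ and of almost all $\kappa_i$. By Zariski's Jacobian criterion, regularity is then a rank condition on the derivatives of the defining equations with respect to the coordinates and to $t$. This is a first order condition on the differential field, so it is preserved. We have a contradiction.
\end{proof}

The next proof uses two ideas from characteristic $0$. Steps 2--4 follow the study of multiplicities along Seshadri curves in \cite{EKL}\cite{HK}, with Lemma \ref{l-generation} in place of differentiation. Step 6 is the comparison of singularities on a bounded model from \cite[\S4]{B2}.

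\begin{prop}\label{p-bounded}
There is a number $v$ such that every $\Q$-factorial terminal Fano $3$-fold $X$ with $\rho(X)=1$ and $(-K_X)^3\le27$ is birational to a projective variety of degree at most $v$.
\end{prop}
\begin{proof}
\emph{Step 1.} Put $A=-K_X$, $\varepsilon=\varepsilon(A)$, $m=\lceil10/\varepsilon\rceil$ and $L=mA$. Let $U$ be the open set of smooth points $x$ with $\varepsilon(A;x)>0.9\varepsilon$.

The Seshadri constant of $A$ at a pair of points of $U$ exceeds $0.45\varepsilon$. So for large $q$, the sections of $(1-q)K_X+qL$ separate $4q$-jets at both points simultaneously. Applying the Frobenius trace and \eqref{e-pigeon}, we see that $|L|$ separates $1$-jets at any two points of $U$. Thus $|L|$ is birational, and it suffices to bound $L^3$.

Let $c$ be the constant of Lemma \ref{l-uniform} for $d=10^4$, and put
$$\delta=\frac1{8\cdot10^4c},\qquad\sigma=\frac2\delta,\qquad\tau=10^6\sigma.$$
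If $m<1/\delta$ then $L^3\le27/\delta^3$. So we assume $m\ge1/\delta$ and $L^3>\tau^3$, and derive a contradiction.

Now $\varepsilon(L)\le11$. Hence every smooth point $y$ lies on a curve $V_y$ with
$$L\cdot V_y\le12\mult_yV_y.$$
This remains true over any algebraically closed extension of $k$.

\medskip
\emph{Step 2.} Let $\pi\colon X'\to X$ be a resolution which is an isomorphism over the smooth locus. Let $Z$ be a curve meeting $U$, and $y$ a point of its birational transform $Z'$ with $L\cdot Z\le12\mult_yZ'$. Let $E$ be an exceptional divisor over $X$ whose centre on $X'$ contains $y$. We claim that for every effective $D\equiv uL$ with $u\le2$,
\begin{equation}\label{e-growth}
\ord_ED\le109\,a(E,X)\max\{1,\mult_ZD\}.
\end{equation}

Let $s=\max\{1,\mult_ZD\}$. Take a resolution $Y\to X$ which extracts $E$ and on which the moving part $H$ of $|L|$ is free. If the centre of $E$ on $X$ is $Z$, the claim follows from the inequality $\ord_ED\le a(E,X)\mult_ZD$, valid at any regular point. Otherwise we can assume that $Y\to X$ is an isomorphism at the generic point of $Z$, and then so is the contraction defined by $H$.

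Let $D_Y$ be the birational transform of $D$. The pair $(Y,\frac1sD_Y)$ is lc at the generic point of $Z$. Apply Lemma \ref{l-generation} to the components which contain $Z$, and add back the others. We get an effective divisor in the class $K_Y+\frac1sD_Y+7H$ which does not contain $Z$.

Its pushdown $D^*$ to $X$ satisfies $D^*\equiv u'L$ with $u'\le9$, and
$$\ord_ED^*\ge\tfrac1s\ord_ED-a(E,X).$$
Since $X'$ is smooth and $X$ is terminal,
$$\ord_ED^*\le a(E,X')\mult_y\pi^*D^*\le a(E,X)\mult_y\pi^*D^*.$$
Finally $\mult_y\pi^*D^*\le D^*\cdot Z/\mult_yZ'\le108$. This proves \eqref{e-growth}.

When $y\in U$, taking for $E$ the blowup of $y$ gives
\begin{equation}\label{e-growth2}
\mult_yD\le327\max\{1,\mult_ZD\}.
\end{equation}

\medskip
\emph{Step 3.} Call a prime divisor $G$ \emph{small} if $h^0(G)\ge2$ and $G\equiv\gamma L$ with $\gamma\le\delta$. In Steps 3 and 4 we assume that there is no small divisor.

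Only countably many prime divisors have $h^0=1$. Let $x\in U$ lie on none of them. Since $L^3>\tau^3$, there is an effective $D_x\equiv uL$ with $u\le1$ and $\mult_xD_x\ge\tau$, all of whose components contain $x$. None of these components is small, so the coefficients of $D_x$ are at most $1/\delta$. In particular $D_x$ has multiplicity greater than $\sigma$ along only finitely many curves meeting $U$.

By \eqref{e-growth2}, $D_x$ has multiplicity at least $\tau/327$ along $V_x$. So it has multiplicity at least $\tau/327^2>\sigma$ along $V_y$ for every $y\in V_x\cap U$. Therefore $V_y=V_x$ for general $y\in V_x$. Such a $y$ is a smooth point of $V_x$, so $L\cdot V_x\le12$.

\medskip
\emph{Step 4.} It follows that $X$ is covered by a two-dimensional family of curves of $L$-degree at most $12$. Let $\mathcal Z\to X$ be the generically finite morphism from its normalized total space. These curves have $A$-degree strictly between $0$ and $1$, so they meet the singular locus. Hence they all pass through one singular point $o$. So some prime divisor of $\mathcal Z$ dominates the parameter surface and is contracted to $o$.

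This divisor induces a divisor $E_0$ over $X$ centred at $o$. Choose $X'$ as in Step 2 so that $E_0$ appears on it. There is a dense open set $E_0^\circ\subseteq E_0$, missing the other components of $\pi^{-1}(o)$, such that each $y\in E_0^\circ$ lies on the birational transform of a member $Z_y$ of the family which meets $U$.

Take two very general points $y_1,y_2\in E_0^\circ$ and very general points $x_i\in Z_{y_i}$. Put
$$D=D_{x_1}+D_{x_2},\qquad\Gamma=\frac{654}\tau D,\qquad K_{X'}+\Gamma'=\pi^*(K_X+\Gamma).$$
The coefficients of $D$ are at most $\sigma$, and those of $\Gamma$ are less than $1$. By \eqref{e-growth2}, $\Gamma$ has multiplicity at least $2$ along each $Z_{y_i}$. So $y_1$ and $y_2$ lie in the non-klt locus of $(X',\Gamma')$.

Because $\pi_*\Gamma'\ge0$, this locus meets each fibre of $\pi$ in a connected set \cite[Theorem 1.2]{NT}. Hence it contains a curve in $E_0$ through $y_1$. Each point $y\in E_0^\circ$ of this curve lies on the centre of an exceptional divisor $E$ over $X$ with $\ord_ED\ge\frac\tau{654}a(E,X)$. By \eqref{e-growth}, $\mult_{Z_y}D>\sigma$.

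This holds for infinitely many distinct curves $Z_y$, which is impossible as the coefficients of $D$ are at most $\sigma$. So a small divisor exists.

\medskip
\emph{Step 5.} Take a pencil containing a small divisor. It has no fixed component, and its generic member $G\equiv\gamma L$ is a geometrically integral surface over $\kappa=k(t)$. Resolve $X$ and the pencil, and let $G''$ be the generic fibre. It is a regular surface, and
\begin{equation}\label{e-terminal}
K_{G''}\equiv R-A,\qquad R=\sum(a(E,X)-1)E|_{G''}\ge0.
\end{equation}
We show that $L^2\cdot G\le10^4$. Suppose not.

In this step we work over the separable closure of $\kappa$, which preserves regularity and normality. Let $G'\to G^\nu$ be the minimal resolution of the normalization of $G$. Choose a very general smooth rational point $x\in G$. In particular $x$ lies on no curve of negative self-intersection on $G'$.

Since $12\gamma<1$, the curve $V_x$ over $\overline\kappa$ is contained in $G$. It gives an integral curve $V\subset G^\nu$ with $L\cdot V\le12\mu$, where $\mu=\mult_xV$. Let $V'\subset G'$ be its birational transform. By adjunction,
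$$K_{G'}\cdot V'\le K_{G^\nu}\cdot V\le(K_X+G)\cdot V\le12\delta\mu.$$
The transform of $V'$ on the blowup of $x$ has $\chi(\OO)\le h^0(\OO)\le\mu$. So the genus formula and the Hodge index theorem give
$$\mu^2-3\mu\le(K_{G'}+V')\cdot V'\le12\delta\mu+\frac{144\mu^2}{10^4}.$$
Hence $\mu\le3$ and $L\cdot V\le36$.

By \eqref{e-terminal}, $K_{G'}\cdot V'\ge-A\cdot V>-1$. This number is an integer and $V'^2\ge0$, so $(K_{G'}+V')\cdot V'\ge0$. On the other hand, using Mumford's intersection numbers,
$$(K_{G^\nu}+V)\cdot V\le36\delta+\frac{36^2}{10^4}<\frac12.$$

Write the pullback of $K_{G^\nu}+V$ as $K_{G'}+V'+\sum b_ee$, with $b_e\ge0$. Suppose an exceptional curve $e$ meets $V'$, and let $h=h^0(\OO_e)$. Then
$$-b_ee^2\ge K_{G'}\cdot e+V'\cdot e\ge\max\{0,-e^2-2h\}+h\ge-\tfrac12e^2.$$
So $b_e\ge\frac12$, which contradicts the previous paragraph.

Thus $V$ lies in the regular locus of $G^\nu$. As $X$ has isolated singularities, another member of the pencil restricts to an integral Weil divisor on $G^\nu$. So $G\cdot V$ is an integer. But $0<G\cdot V\le36\delta<1$, a contradiction.

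\medskip
\emph{Step 6.} We return to the field $\kappa$. We may assume that the moving part $H$ of $|L|$ is free on our resolution. It maps $G''$ birationally onto a surface of degree at most $L^2\cdot G\le10^4$. Let $\Sigma$ and $P$ be given by Lemma \ref{l-uniform}. We may assume there is a morphism $\rho\colon G''\to\Sigma$.

Let $C$ be the restriction to $G''$ of the fixed part of the pullback of the pencil. Then $C\ge0$, and $C\equiv\gamma L$ is nef. So $C_\Sigma=\rho_*C$ is nef and $C\le\rho^*C_\Sigma$. At each point of $\Sigma$ the multiplicity of $C_\Sigma$ is at most
$$C_\Sigma\cdot P\le c\,C\cdot H\le10^4c\gamma=\frac\gamma{8\delta}.$$
Since $\Sigma$ is regular, every curve $e\subset G''$ satisfies
\begin{equation}\label{e-bounded}
\ord_eC\le\ord_e\rho^*C_\Sigma\le\frac\gamma{8\delta}\,a(e,\Sigma).
\end{equation}

We have $A\equiv C/(m\gamma)$ on $G''$. So \eqref{e-terminal} and the negativity lemma give
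$$K_{G''}-\rho^*K_\Sigma=(R-\rho^*\rho_*R)+\frac1{m\gamma}(\rho^*C_\Sigma-C).$$
Regard $e$ also as a divisor over $X$. Compare coefficients, using \eqref{e-bounded} and $m\delta\ge1$, to get $a(e,\Sigma)\le a(e,X)+\frac18a(e,\Sigma)$. Using \eqref{e-bounded} again, we conclude that
$$\ord_eC\le\tfrac17a(e,X)\quad\text{for every curve }e\subset G''.$$

However, the members of the pencil are ample, so the base locus contains a curve. At its generic point $X$ is a regular surface germ. Resolve the pencil there by successively blowing up base points. Each of these has multiplicity at least $1$, so along each exceptional divisor $e$ the pencil vanishes to order at least $a(e,X)-1\ge\frac12a(e,X)$. One of these divisors dominates the parameter line of the pencil, and we may assume it appears on $G''$. This is the final contradiction.
\end{proof}

\section{Proof of main results}\label{s-main}

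The proof of Theorem \ref{t-genus} was given in Section \ref{s-curves}.

\begin{proof}[Proof of Theorem \ref{t-torsion}]
By \ref{ss-ft} and Theorem \ref{t-descent}, we may replace the $3$-fold by a terminal Mori model $X$. By Lemmas \ref{l-fibred} and \ref{l-large}, we may assume that Proposition \ref{p-bounded} applies. So $X$ is birational to a geometric fibre of a fixed projective family of finite type over $\Z$.

Resolve the geometric generic fibres and use Noetherian induction. We get finitely many smooth projective families, of finite type over $\Z$, such that $X$ is birational to a geometric fibre $\widetilde X$ of one of them. The schemes $\Pic^\tau$ of these families are of finite type. So the number of components of $\Pic^\tau(\widetilde X)$ is bounded. As the Picard variety is trivial, the torsion subgroup of $\Pic(\widetilde X)$ has bounded order.

This subgroup is a birational invariant of smooth projective varieties. Since $N$ is torsion, and pulling back to a resolution preserves its order, that order is bounded.
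\end{proof}

\begin{proof}[Proof of Theorem \ref{t-contraction}]
Since $aD-(K_X+B)$ is nef and big, there is a big klt $\Q$-boundary $\Delta$ with $K_X+\Delta\sim_\Q aD$. The contraction $f$ exists by \cite[Theorem 1.2]{BW}, and it is of Fano type. Theorem \ref{t-descent} gives an ample Cartier divisor $L$ with $D\sim f^*L$.

If $\dim W\ge2$, apply Propositions \ref{p-bases} and \ref{p-criterion}. If $W$ is a curve of genus $g$, Theorem \ref{t-genus} gives $2g-2\le142a\deg L$. Then $\deg lL\ge2g+1$ for all $l\ge145a$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-main}]
There are a big klt $\Q$-boundary $\Delta$ and a divisor $P_0$ pulled back from $Z$ such that $K_X+\Delta\sim_\Q aD+P_0$. Let $P$ be the pullback of a sufficiently ample Cartier divisor on $Z$. By the cone theorem $D+P$ is nef. Also $a(D+P)-(K_X+\Delta)$ is nef, and it becomes ample once we remove a small ample part from $\Delta$.

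If a multiple of $D+P$ is free, then the same multiple of $D$ is free over $Z$. So we may assume that $Z$ is a point. Now take $m=m_0m_1$, and apply Theorem \ref{t-contraction} if $D\not\equiv0$ and Theorem \ref{t-torsion} if $D\equiv0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABL} E. Arvidsson, F. Bernasconi, J. Lacini, \emph{On the Kawamata--Viehweg vanishing theorem for log del Pezzo surfaces in positive characteristic}, Compos. Math. 158 (2022).

\bibitem{Ber} F. Bernasconi, \emph{On the base point free theorem for klt threefolds in large characteristic}, Ann. Sc. Norm. Super. Pisa 22 (2021); arXiv:1907.10396.

\bibitem{BT} F. Bernasconi, H. Tanaka, \emph{On del Pezzo fibrations in positive characteristic}, J. Inst. Math. Jussieu 21 (2022).

\bibitem{B1} C. Birkar, \emph{Existence of flips and minimal models for 3-folds in char $p$}, Ann. Sci. \'Ec. Norm. Sup\'er. 49 (2016).

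\bibitem{B2} C. Birkar, \emph{Anti-pluricanonical systems on Fano varieties}, Ann. of Math. 190 (2019).

\bibitem{BW} C. Birkar, J. Waldron, \emph{Existence of Mori fibre spaces for 3-folds in char $p$}, Adv. Math. 313 (2017); arXiv:1410.4511.

\bibitem{CTX} P. Cascini, H. Tanaka, C. Xu, \emph{On base point freeness in positive characteristic}, Ann. Sci. \'Ec. Norm. Sup\'er. 48 (2015).

\bibitem{CP} V. Cossart, O. Piltant, \emph{Resolution of singularities of threefolds in positive characteristic I, II}, J. Algebra 320 (2008), 321 (2009).

\bibitem{DF} G. Di Cerbo, A. Fanelli, \emph{Effective Matsusaka's theorem for surfaces in characteristic $p$}, Algebra Number Theory 9 (2015).

\bibitem{EKL} L. Ein, O. K\"uchle, R. Lazarsfeld, \emph{Local positivity of ample line bundles}, J. Differential Geom. 42 (1995).

\bibitem{HW} C. Hacon, J. Witaszek, \emph{On the rationality of Kawamata log terminal singularities in positive characteristic}, Algebr. Geom. 6 (2019).

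\bibitem{HX} C. Hacon, C. Xu, \emph{On the three dimensional minimal model program in positive characteristic}, J. Amer. Math. Soc. 28 (2015).

\bibitem{HK} J.-M. Hwang, J. Keum, \emph{Seshadri-exceptional foliations}, Math. Ann. 325 (2003).

\bibitem{J} X. Jiang, \emph{Boundedness and Kawamata--Viehweg vanishing for threefolds of Fano type in large characteristic}, arXiv:2611.32354.

\bibitem{KT} T. Kawakami, H. Tanaka, \emph{Global $F$-regularity for weak del Pezzo surfaces}, arXiv:2404.04790.

\bibitem{K1} J. Koll\'ar, \emph{Effective base point freeness}, Math. Ann. 296 (1993).

\bibitem{K2} J. Koll\'ar, \emph{Singularities of the minimal model program}, Cambridge University Press (2013).

\bibitem{Laz} R. Lazarsfeld, \emph{Positivity in algebraic geometry I}, Springer (2004).

\bibitem{MS} M. Musta\c{t}\u{a}, K. Schwede, \emph{A Frobenius variant of Seshadri constants}, Math. Ann. 358 (2014).

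\bibitem{NT} Y. Nakamura, H. Tanaka, \emph{A Witt Nadel vanishing theorem for threefolds}, Compos. Math. 156 (2020).

\bibitem{S} K. Schwede, \emph{$F$-adjunction}, Algebra Number Theory 3 (2009).

\bibitem{T} H. Tanaka, \emph{Minimal model program for excellent surfaces}, Ann. Inst. Fourier 68 (2018).

\bibitem{Wal} J. Waldron, \emph{The LMMP for log canonical 3-folds in characteristic $p>5$}, Nagoya Math. J. 230 (2018); arXiv:1603.02967.

\bibitem{Wat} K.-i. Watanabe, \emph{$F$-regular and $F$-pure normal graded rings}, J. Pure Appl. Algebra 71 (1991).

\bibitem{W1} J. Witaszek, \emph{Effective bounds on singular surfaces in positive characteristic}, Michigan Math. J. 66 (2017).

\bibitem{W2} J. Witaszek, \emph{On the canonical bundle formula and log abundance in positive characteristic}, Math. Ann. 381 (2021).

\end{thebibliography}

\end{document}
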